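\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\ptl}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Asymptotically de Sitter data with several black holes]{On the Mass of Axisymmetric Asymptotically de Sitter Data with Several Rotating Black Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 83C05, Secondary 83C57, 58E20, 30C35}

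\begin{abstract}
We consider axisymmetric, asymptotically de Sitter initial data with mean curvature bounded by $\sqrt{3\Lambda}$ and prove the sharp Penrose inequality with angular momentum for any number of black holes. Matter is allowed, the mean curvature need not be constant and the data may be large. The result includes maximal data with $\Lambda=0$.
\end{abstract}
\maketitle

\section{Initial Data for Einstein's Equations}

A spacelike hypersurface of a 3+1 dimensional spacetime carries a metric $g$ and a second fundamental form $K$. Einstein's equations with cosmological constant $\Lambda\ge0$ tie these to the energy density $\mu$ and the momentum density $j$ of the matter:
\begin{equation}\label{constraints}
R_g+(\tr K)^2-|K|^2=2\Lambda+16\pi\mu,\qquad \dv\big(K-(\tr K)g\big)=8\pi j.
\end{equation}
For $\Lambda>0$ several notions of mass are in use (see \cite{ALP,ABM} for recent ones). We shall work with the mass $m$ of Luo, Xie and Zhang \cite{LXZ}, which is adapted to the flat slicing of de Sitter space. They proved $m\geq0$ when the dominant energy condition holds and $\tr K\le\sqrt{3\Lambda}$. Without a bound on $\tr K$ the mass can be negative \cite{LZ}. Gudapati \cite{G} treated axisymmetric vacuum data of constant mean curvature on $\RR^3$ and, following Brill \cite{Brill}, wrote $m$ as an explicit positive integral.

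Our aim is to replace this positivity by the optimal lower bound. If $J$ is the total angular momentum and $A$ is the least area that encloses all the black holes, we shall prove (Theorem \ref{main} and Corollary \ref{bdry})
\begin{equation}\label{penrose}
m\ \ge\ \fM(A,J):=\begin{cases}\sqrt{\dfrac{A}{16\pi}+\dfrac{4\pi J^2}{A}},&A>8\pi|J|,\\[2mm] \sqrt{|J|},&A\le 8\pi|J|.\end{cases}
\end{equation}

The earlier work on \eqref{penrose} concerns $\Lambda=0$. For $J=0$ it is the Riemannian Penrose inequality \cite{HI,Bray}. The bound $m\ge\sqrt{|J|}$ is due to Dain \cite{Dain} for one black hole. For several, Han, Khuri, Weinstein and Xiong \cite{HKWX1} reduced it to a black hole uniqueness problem, which they took up in \cite{HKWX2}; we do not claim this branch as new. Khuri, Sokolowsky and Weinstein \cite{KSW}, building on \cite{CN}, obtained the first branch for one black hole up to a horizon integral of unknown sign. The sharp inequality was recently proved in a manuscript of OpenAI \cite{OAI} for electrovacuum data with a \emph{connected} horizon, without assuming maximality. To our knowledge, the first branch with $J\ne0$ has been open for disconnected horizons, already for maximal vacuum data with $\Lambda=0$.

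The proof has three steps. We cut the orbit space so that the boundary becomes a set of rods of prescribed total length, on which the area density is bounded below. We then bound $m$ by the energy of the harmonic map with those rods. Finally we slide the rods together, which lowers the energy and ends at Kerr. The idea of the cut, for one component, is from \cite{OAI}; we construct it for several components by an extremal argument in the manner of Beurling \cite{Beu}. The second step follows \cite{KSW,SZ}. The third adapts to rods the motion of punctures in \cite{HKWX1}.

\subsection{Axisymmetric Initial Data}
Let $(\rho,z,\phi)$ be cylindrical coordinates on $\RR^3$. We put $\zeta=z+i\rho$, $r=|\zeta|$ and $\HH=\{\rho>0\}$. From now on $\nabla$, $\dv$ and $\Delta$ are the flat operators of $\HH$, and $\Delta_0=\Delta+\rho^{-1}\ptl_\rho$.

\begin{definition}\label{data}
Axisymmetric asymptotically de Sitter data with $n\ge0$ black holes are smooth $\ptl_\phi$-invariant solutions of \eqref{constraints} on $\RR^3\setminus\{p_1,\dots,p_n\}$, with the punctures $p_i$ on the axis, such that
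\begin{equation}\label{brill}
g=e^{2\alpha-2U}(d\rho^2+dz^2)+\rho^2e^{-2U}(d\phi+B_\rho d\rho+B_zdz)^2
\end{equation}
and the following hold.
\begin{enumerate}
\item $U$ and $\alpha$ are smooth away from the punctures, and $\alpha=0$ on the axis.
\item $e^{\alpha-2U}\ge c_0|\zeta-p_i|^{-2}$ near each $p_i$, for some $c_0>0$.
\item As $r\to\infty$, $U,\alpha=O_2(r^{-1})$, $B=O_1(r^{-2})$ and $|K-\sqrt{\Lambda/3}\,g|=O(r^{-2})$, and the limit
\begin{equation}\label{mass}
m=\frac14\lim_{r\to\infty}\int_0^\pi\Big(\ptl_r(2U-\alpha)+\frac\alpha r\Big)r^2\sin\theta\,d\theta
\end{equation}
exists.
\end{enumerate}
\end{definition}

Condition (2) holds at asymptotically flat and asymptotically cylindrical inner ends. The existence of the coordinates \eqref{brill}, and the identity of \eqref{mass} with the ADM energy of $g$, are discussed in \cite{C}. Thus $m$ is the mass of \cite{LXZ,G}, their constant scale factor being absorbed in the coordinates. Throughout we assume
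\begin{equation}\label{energy}
\mu\ge0,\qquad j(\ptl_\phi)=0,\qquad |\tr K|\le\sqrt{3\Lambda}.
\end{equation}

\begin{remark}
The gauge of \cite{G} is $|\tr K|=\sqrt{2\Lambda}$. In vacuum it gives $R_g=|K|^2\ge2\Lambda/3$, so it cannot persist in an end where the curvature decays. We therefore use the asymptotic condition on $K$ from \cite{LXZ}. Condition \eqref{energy} allows the value $\sqrt{2\Lambda}$ on any compact set.
\end{remark}

Set
\[
u=\log\rho-U,\qquad \nu=\alpha-2U+\log\rho .
\]
Rotating an arc of $\HH$ gives a surface of area $2\pi\int e^\nu|d\zeta|$. We define $A$ as the infimum of the total area over finite families of disjoint piecewise $C^1$ arcs, with endpoints on the axis, that separate every puncture from infinity. If $n\geq1$ then $A>0$, because $e^\nu\ge c_0\rho|\zeta-p_1|^{-2}$ on $\HH$ after decreasing $c_0$. If $n=0$ then $A=0$.

\subsection{The Reduced Hamiltonian Constraint}
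Let $\Pi$ be the part of $K(\ptl_\phi,\cdot)$ orthogonal to $\ptl_\phi$. Since $j(\ptl_\phi)=0$, the momentum constraint says that $2e^u\,{*\Pi}$ is closed on $\HH$. It is therefore $dv$ for a twist potential $v$. With $\mathring K$ the trace-free part of $K$,
\[
T:=\tfrac14e^{-4u}|\nabla v|^2\le\tfrac12e^{2\alpha-2U}|\mathring K|^2 .
\]
In particular
\begin{equation}\label{dv}
|\nabla v|\le C\rho^2/(1+r^2)\quad\text{outside any neighbourhood of the punctures.}
\end{equation}
So $v$ is constant on each component of the axis. Its values $v_\pm$ on the two unbounded components satisfy $v_+-v_-=8J$, where $J=\frac1{8\pi}\oint K(\ptl_\phi,\cdot)$ is the flux through a large sphere, suitably oriented.

Brill's formula for $R_g$ (see \cite{C,KSW}) turns the Hamiltonian constraint into
\begin{equation}\label{ham}
2\Delta_0U-\Delta\alpha=|\nabla U|^2+T+\cS,\quad\text{equivalently}\quad -\Delta\nu=|\nabla u|^2+T+\cS,
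\end{equation}
where
\[
\cS=e^{2\alpha-2U}\Big(8\pi\mu+\Lambda-\tfrac13(\tr K)^2+\tfrac12|\mathring K|^2\Big)-T+\tfrac14\rho^2e^{-2\alpha}(\ptl_zB_\rho-\ptl_\rho B_z)^2 .
\]
By \eqref{energy}, $\cS\ge0$. Note that $|\nabla u|^2+T=|d\Phi|^2$, where $\Phi=(u,v)$ takes values in the hyperbolic plane with metric $du^2+\frac14e^{-4u}dv^2$.

\begin{remark}\label{low}
The proof of \eqref{penrose} uses only \eqref{dv}, \eqref{ham} with $\cS\geq0$, conditions (2) and (3) on $U$ and $\alpha$, and the following regularity. The functions $U,\alpha$ are continuous up to the axis away from the punctures, with $\alpha=0$ there; $U,v$ are locally Lipschitz in $\HH$; and $\nu\in W^{2,p}_{\rm loc}(\HH)$ for all $p<\infty$.
\end{remark}

\subsection*{The Kerr and Schwarzschild-de Sitter Slices}
Fix $J$. For each $\ell>0$ there is one Kerr black hole with angular momentum $J$ whose mass $m_\ell$ satisfies $\ell=2\sqrt{m_\ell^2-J^2/m_\ell^2}$. Its horizon area $A_\ell=8\pi m_\ell(m_\ell+\ell/2)$ increases from $8\pi|J|$ to $\infty$ with $\ell$, and $m_\ell=\fM(A_\ell,J)$. In Weyl coordinates the exterior of a Boyer--Lindquist slice has the form \eqref{brill} with $\cS=0$. The horizon is a segment of length $\ell$ of the line $\rho=0$, on which $e^\nu$ is the constant $A_\ell/2\pi\ell$.

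Adding $\sqrt{\Lambda/3}\,g$ to the second fundamental form of the complete two-ended slice gives vacuum data as in Definition \ref{data}, with $A=A_\ell$. Hence \eqref{penrose} is sharp for every $\Lambda\ge0$. For $J=0$ these data are the planar slices of Schwarzschild-de Sitter.

\section{Conformal Cuts of the Orbit Space}

Suppose $n\ge1$. Fix $\ell>0$ and put $\nu_*=\log(A/2\pi\ell)$. A \emph{rod set} $c$ is a finite union of disjoint nondegenerate compact intervals of the real axis. We write $|c|$ for its length, $d_c=\dist(\cdot,c)$ and $L_c=1+|\log d_c|$. Let $D_1,\dots,D_n$ be closed discs of radius $\varepsilon$ about the punctures, with $\varepsilon$ to be fixed in Proposition \ref{cut}.

\begin{definition}
A cut is a rod set $c$ with $|c|\le\ell$ together with a univalent map $f:\CC\setminus c\to\CC$ such that
\[
f(\bar\zeta)=\overline{f(\zeta)},\qquad f(\zeta)=\zeta-\varkappa(f)\zeta^{-1}+O(r^{-2}),
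\]
the omitted set $H_f$ contains every $D_i$, and every component of $H_f$ contains some $D_i$.
\end{definition}

A cut has at most $n$ rods and maps $\HH$ into $\HH$. It provides new isothermal coordinates, in which the data become
\[
U_f=U\circ f+\log\frac{\rho}{\im f},\qquad \alpha_f=\alpha\circ f+\log\frac{\rho|f'|}{\im f},\qquad v_f=v\circ f,
\]
with $\nu_f=\nu\circ f+\log|f'|$ and $\cS_f=|f'|^2\,\cS\circ f$. These again satisfy \eqref{ham}, so $\nu_f$ is superharmonic. Since $U_f-U$ and $\alpha_f-\alpha$ are $O_1(r^{-2})$, the mass \eqref{mass} is unchanged.

\begin{lemma}\label{dist}
The sets $c$ and $H_f$ and the functions $f(\zeta)-\zeta$ are bounded uniformly over all cuts. On bounded subsets of $\HH$, again uniformly,
\begin{equation}\label{distortion}
1\le\frac{\im f}{\rho}\le\frac C{d_c},\qquad |f'|\le\frac C{d_c},\qquad \big|\log|f'|\big|\le CL_c .
\end{equation}
\end{lemma}

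\begin{proof}
Let $\varphi=\zeta+O(r^{-1})$ be univalent off $c$ and commute with conjugation. The maximum principle gives $\im\varphi\ge\rho$ in $\HH$, and hence $\varphi'\ge1$ on $\RR\setminus c$. Apply this to $\varphi=f_1^{-1}\circ f$, where $f_1:\CC\setminus c_1\to\CC\setminus H_1$ is the normalized slit map of one component $H_1$ of $H_f$. This $\varphi$ maps $\RR\setminus c$ injectively into $\RR\setminus c_1$. Comparing lengths in $[-R,R]$ as $R\to\infty$, we get
\[
\ell\ge|c|\ge|c_1|=4\operatorname{cap}H_1\ge\operatorname{diam}H_1 .
\]
As $H_1$ contains a puncture, $H_f$ lies in a fixed disc $\{r\le R_1\}$. The classical bound for univalent maps of the exterior of a disc gives $c\subset[-2R_1,2R_1]$. The maximum principle then gives $|f-\zeta|\le3R_1$.

Cauchy's estimate bounds $|f'|$. The bound on $\im f/\rho$ is immediate if $d_c\le2\rho$, and otherwise follows by integrating $f'$ from the axis. Finally, integrate Koebe's inequality $|f''/f'|\le4/d_c$ from $\zeta$ to $\zeta+i$. At $\zeta+i$ the function $\log|f'|$ is bounded, because the cuts form a normal family with univalent limits.
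\end{proof}

\begin{definition}
A cut is admissible if $\liminf_{\zeta\to x}\nu_f(\zeta)\ge\nu_*$ for all but finitely many $x\in c$.
\end{definition}

\begin{lemma}\label{barrier}
Let $\psi=(\nu_*-\nu_f)_+$ for an admissible cut. Then $\int_c\psi(z+i\delta)\,dz\to0$ as $\delta\to0$. If $x\in c$ has distance $t>0$ from the endpoints of the rods, then
\begin{equation}\label{E}
\psi(x+i\rho)\le C(1+|\log t|)\,\rho/t\qquad(0<\rho\le1),
\end{equation}
with $C$ independent of the cut.
\end{lemma}

\begin{proof}
The function $\psi$ is subharmonic. Since $\nu-\log\rho$ is bounded outside the $D_i$, \eqref{distortion} gives $\psi\le C(1+|\log\rho|)$ on bounded sets. This implies \eqref{E} for $\rho>t/2$.

Suppose that $\int_{x-t}^{x+t}\psi(z+i\delta)\,dz\to0$ for some $x$ and $t$. Bound $\psi$ by its Poisson integral in the half disc of radius $t$ centred at $x+i\delta$, and let $\delta\to0$. The diameter contributes nothing. Seen from $x+i\rho$ with $\rho\le t/2$, harmonic measure on the semicircle is at most $C(\rho/t)\,d\theta$. So \eqref{E} holds for this $x$ and $t$.

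By admissibility we may take for $t$ half the distance from $x$ to the endpoints and exceptional points. Using the logarithmic bound within distance $\delta$ of those points, we obtain $\int_c\psi(z+i\delta)\,dz=O(\delta\log^2\delta)$. The previous paragraph now applies with the stated $t$.
\end{proof}

\begin{proposition}\label{cut}
For small $\varepsilon$ there is an admissible cut with $|c|=\ell$.
\end{proposition}

\begin{proof}
\emph{An extremal cut.} Let $f$ be the normalized slit map onto the complement of $\bigcup D_i$. By the maximum principle,
\[
\im f^{-1}(\zeta)\le\im\big(\zeta+\varepsilon^2/(\zeta-p_i)\big).
\]
Both sides vanish on $\ptl D_i$, so $|(f^{-1})'|\le2\sin\theta$ there, $\theta$ being the polar angle about $p_i$. Thus $|c|\le4n\varepsilon$. Condition (2) gives $e^\nu\ge c_0\varepsilon^{-1}\sin\theta$ on $\ptl D_i$. So this is an admissible cut for small $\varepsilon$, which we now fix.

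Take admissible cuts $(c_k,f_k)$ along which $\varkappa$ tends to its supremum. By Lemma \ref{dist} we may assume that the endpoints converge. Let $c$ be the union of the limiting intervals. We may also assume that $f_k\to f$ locally uniformly off $c$. The limit is univalent and omits the $D_i$.

Let $\gamma$ be a small loop about a component of $c$. For large $k$ the loop $f_k(\gamma)$ surrounds some $D_i$, and hence so does $f(\gamma)$. Thus each component of $H_f$ contains a disc, and in particular no component of $c$ is a point. The estimate \eqref{E} passes to the limit away from the limits of the endpoints. So $(c,f)$ is an admissible cut maximizing $\varkappa$. Assume, for a contradiction, that $|c|<\ell$.

\emph{Enlarging the omitted set.} For $1<\beta\le2$ consider
\[
G(\zeta)=\beta\coth(\beta\operatorname{arccoth}\zeta)=\zeta+\frac{\beta^2-1}{3\zeta}+\cdots .
\]
It maps the exterior of a symmetric lens with vertices $\pm1$ onto $\CC\setminus[-\beta,\beta]$. With $s=\operatorname{arccoth}\zeta$ we have $G'=\beta^2\sinh^2s/\sinh^2\beta s$. So $0<G'\le1$ on the real axis outside the lens. On the upper arc of the lens, $s=t-i\pi/2\beta$ with $t$ real, and
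\[
|G'|\le\beta^2\cosh^2t/\cosh^2\beta t .
\]
Hence $|G'|\le\beta^2$ on this arc, and $|G'|\le e^{-1}$ off a compact subarc $\gamma_\beta\subset\HH$. We claim:
\begin{itemize}
\item[$(*)$] for fixed $\beta$, there are no real sequences $x_k\to x\in\operatorname{int}c$ and $s_k\downarrow0$ with $\nu_f\ge\nu_*+2\log\beta$ on $x_k+s_k\gamma_\beta$.
\end{itemize}
Otherwise put $G_k(\zeta)=x_k+s_kG((\zeta-x_k)/s_k)$. For large $k$, \eqref{E} gives $\nu_f\ge\nu_*-1$ on the whole upper arc of the small lens. Therefore $\nu_f-\log|G_k'|\ge\nu_*$ on that arc. On the remainder of $c$ we have $G_k'\le1$. So $f\circ G_k^{-1}$ is an admissible cut, whose rods have length at most $|c|+2\beta s_k<\ell$. Its coefficient is $\varkappa(f)+s_k^2(\beta^2-1)/3$, which contradicts maximality.

\emph{Consequences of $(*)$.} The oscillation of $\nu_f$ on hyperbolic balls of a fixed radius is bounded. This follows from Harnack's inequality for $\im f$, Koebe's theorem for $f'$ and the boundedness of $(\nu-\log\rho)\circ f$. Hence $(*)$ with $\beta=2$ shows that $\nu_f$ is bounded above near each interior point of $c$.

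Near such a point the harmonic function $\log|f'|=\nu_f-\nu\circ f$ is bounded below, and $f$ is bounded. By Fatou's theorem, $e^{\nu_f}$ has nontangential limits almost everywhere on $c$. By $(*)$ with $\beta$ close to $1$, these limits are at most $e^{\nu_*}$. Dominated convergence gives, for compact intervals $I\subset\operatorname{int}c$,
\[
\limsup_{\delta\to0}\int_Ie^{\nu_f(z+i\delta)}\,dz\le e^{\nu_*}|I| .
\]

\emph{A short enclosure.} The image under $f$ of a bounded set has finite area. By the length--area inequality, each endpoint is the centre of arbitrarily small semicircles whose images are arbitrarily short. Moreover $e^\nu$ is bounded on these images. Enclose each rod by an arc made of pieces of two such semicircles and a segment of $\{\rho=\delta\}$, and let $\delta\to0$. The images of these arcs separate the punctures from infinity. Hence
\[
A\le2\pi e^{\nu_*}|c|=A|c|/\ell<A,
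\]
a contradiction.
\end{proof}

\section{The Energy of a Rod Set and the Case with One Rod}

Let $c$ have rods $c_1,\dots,c_N$, listed from bottom to top, of lengths $\ell_i$. Let $\Gamma_0,\dots,\Gamma_N$ be the components of $\RR\setminus c$. We fix constants $v_0,\dots,v_N$ with $v_0=v_-$ and $v_N=v_+$.

\subsection{A Renormalized Energy}

\begin{definition}
A locally Lipschitz pair $(U,v)$ on $\HH$ is tame for $c$ if the following hold.
\begin{itemize}
\item On bounded sets, $|U|\le CL_c$ and $|v|\le C$, and for some $p$ we have $|v-v_j|\le C\rho^3d_c^{-p}$ whenever $z\in\Gamma_j$.
\item For large $r$, $|U|\le C/r$, and $|v-v_\pm|\le C\rho^3/r^2$ whenever $\pm z\ge0$.
\end{itemize}
\end{definition}

By \eqref{dv} and \eqref{distortion}, the pair $(U_f,v_f)$ of a cut is tame, with $v_j$ the value of $v$ on $f(\Gamma_j)$. The Newtonian potential of the rods is
\[
U_c=-\frac12\int_c\frac{dz'}{|\zeta-z'|}.
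\]
It satisfies $\Delta_0U_c=0$ and $\rho\,\ptl_\rho U_c=k_\rho*1_c$, where $k_\rho(z)=\frac12\rho^2(\rho^2+z^2)^{-3/2}$. Since $\int k_\rho\,dz=1$ and $\int|z|k_\rho\,dz=\rho$,
\begin{equation}\label{kernel}
\|1_c-k_\rho*1_c\|_{L^1(\RR)}\le2N\rho .
\end{equation}
For a tame pair put $\bar U=U-U_c$ and $e=|\nabla\bar U|^2+T$, and define
\begin{equation}\label{Edef}
\cE_c(U,v)=\lim_{\delta\to0}\Big\{\int_{\rho>\delta}\rho\,(|\nabla U|^2+T)+\int_c\big(2U(z+i\delta)-\log\delta\big)\,dz\Big\}.
\end{equation}

\begin{lemma}\label{split}
The limit exists in $(-\infty,\infty]$, and $\cE_c(U,v)=\int_\HH\rho\,e+W(c)$, where
\[
W(c)=\sum_i\ell_i(1-\log2\ell_i)-\sum_{i<j}\int_{c_i}\int_{c_j}\frac{dz\,dz'}{|z-z'|}.
\]
If the gaps shrink to zero with the $\ell_i$ fixed, then $W(c)\to|c|(1-\log2|c|)$.
\end{lemma}

\begin{proof}
Integrating by parts with $\Delta_0U_c=0$, the expression in braces becomes
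\[
\int_{\rho>\delta}\rho\,e+\int_c(U_c-\log\delta)\,dz+\int_\RR(1_c-k_\delta*1_c)(U_c+2\bar U)\,dz,
\]
with the line integrals taken at $\rho=\delta$. The last term is $O(\delta|\log\delta|)$ by \eqref{kernel}. On a rod $c_i=[z_1,z_2]$ we have $U_{c_i}-\log\delta\to-\frac12\log\big(4(z_2-z)(z-z_1)\big)$. So the middle term tends to $W(c)$. For the last assertion, apply repeatedly
\[
\int_0^s\!\!\int_0^t\frac{dx\,dy}{x+y}=(s+t)\log(s+t)-s\log s-t\log t .\qedhere
\]
\end{proof}

\begin{proposition}\label{massbound}
For an admissible cut with $|c|=\ell$,
\begin{equation}\label{mb}
4m\ge\cE_c(U_f,v_f)+\ell+\ell\log\frac{A}{2\pi\ell}+\int_\HH\rho\,\cS_f .
\end{equation}
The Kerr exterior with a rod of length $\ell$ has energy
\begin{equation}\label{kerr}
\cE^{\rm Kerr}(\ell)=4m_\ell-\ell-\ell\log\frac{A_\ell}{2\pi\ell}.
\end{equation}
\end{proposition}

\begin{proof}
We drop the subscript $f$. Multiplied by $\rho$, the left side of the first equation in \eqref{ham} is the divergence of $\rho\nabla(2U-\alpha)+\alpha\nabla\rho$. By \eqref{mass}, the flux of this field at infinity is $4m$. Fix $R_0$ large. For $|z|>R_0$ the normal component of the field on $\{\rho=\delta\}$ is $O(\delta/z^2)$. Hence
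\begin{equation}\label{id}
4m=\int_{\rho>\delta}\rho\,(|\nabla U|^2+T+\cS)+\int_{-R_0}^{R_0}\alpha(z+i\delta)\,dz+\delta F'(\delta)+O(\delta),
\end{equation}
where $F(\delta)=\int_{-R_0}^{R_0}(2U-\alpha)(z+i\delta)\,dz$.

For $z\notin c$, \eqref{distortion} bounds $|\alpha|+|U|$ by the integrable function $CL_c(z)$, and $\alpha(z+i\delta)\to0$. For $z\in c$ we use $\alpha=2U-\log\delta+\nu$ and Lemma \ref{barrier}. This gives
\[
\int_{-R_0}^{R_0}\alpha\,dz\ge\int_c(2U-\log\delta)\,dz+\ell\nu_*-o(1),\qquad F(\delta)\le\ell\log\delta+C .
\]
The second inequality forces $\limsup_{\delta\to0}\delta F'(\delta)\ge\ell$. Taking the limit in \eqref{id} along a suitable sequence proves \eqref{mb}.

For Kerr, $\cS=0$ and $\nu\to\log(A_\ell/2\pi\ell)$ in $L^1(c)$. Then \eqref{id} shows that $\delta F'(\delta)$ converges. Its limit is $\ell$, because $F=\ell\log\delta+O(1)$. This proves \eqref{kerr}.
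\end{proof}

\subsection{Harmonic Maps}
The stationary vacuum equations with $\Lambda=0$ reduce to
\begin{equation}\label{hm}
\Delta_0U=2T,\qquad\dv(\rho\,e^{-4u}\nabla v)=0 .
\end{equation}
They say that $\Phi$ is an axisymmetric harmonic map on $\RR^3$ minus the axis. We quote the existence and regularity theory of these maps (see also \cite[\S2]{HKWX2}).

\begin{theorem}[Weinstein \cite{W1,W2}, Li--Tian \cite{LT}]\label{wein}
For every rod set $c$ and all constants $v_0,\dots,v_N$ there is a smooth solution of \eqref{hm} on $\HH$ with the following properties.
\begin{enumerate}
\item $\bar U$ and $v$ are bounded, and $\bar U\to0$ at infinity.
\item $\bar U$ is $C^1$ across each $\Gamma_j$ as a function on $\RR^3$. On $\Gamma_j$ we have $v=v_j$, and $T\to0$ there.
\item $e\le C/r^4$ for large $r$, and $e\le C/d_\ptl$ on bounded sets, where $d_\ptl$ is the distance to the endpoints of the rods.
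\end{enumerate}
For $N=1$ it is the Kerr map.
\end{theorem}

The bound at an endpoint $z_0$ is the same regularity statement as on the axis. Indeed, the substitution $\pm(z-z_0)+i\rho=(s+it)^2$ turns $\Phi$ into a harmonic map on $\RR^2\times\RR^2$ with polar radii $s,t$, singular along the plane $t=0$. The theorem of \cite{LT}, which allows any singular submanifold of codimension two, then bounds $e$ computed with $(s,t)$-derivatives. That quantity is $4d_\ptl\,e$.

By (1)--(3) the solution is tame and has finite energy. We denote this energy by $\cE(c)$.

\begin{proposition}\label{min}
Let $\Phi_0=(u_0,v^0)$ be the map of Theorem \ref{wein}. For every tame pair with the same constants $v_j$,
\[
\cE_c(U,v)\ge\cE(c)+\int_\HH\rho\,|\nabla D|^2,
\]
where $D$ is the hyperbolic distance between $\Phi$ and $\Phi_0$.
\end{proposition}

\begin{proof}
Write $\Phi=\exp_{\Phi_0}V$, so that $|V|=D$. The derivatives of $\Phi_t=\exp_{\Phi_0}tV$ are Jacobi fields in a negatively curved target. Therefore $\ptl_t^2|d\Phi_t|^2\ge2|\nabla D|^2$, as in \cite{SZ}, and
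\[
|d\Phi|^2\ge|d\Phi_0|^2+2\langle d\Phi_0,\nabla V\rangle+|\nabla D|^2 .
\]
Put $u_c=\log\rho-U_c$, and let $e_0$ be the density $e$ of $\Phi_0$. Then $|d\Phi|^2-|d\Phi_0|^2=e-e_0+2\nabla u_c\cdot\nabla(u-u_0)$. Using \eqref{hm} and $\Delta_0u_c=0$, we find
\[
\rho\,(e-e_0)\ge\rho|\nabla D|^2+2\dv Z,\qquad Z=\rho\big(\langle d\Phi_0,V\rangle-(u-u_0)\nabla u_c\big).
\]
Since $\nabla u_0=\nabla u_c-\nabla\bar U_0$,
\[
Z=\rho\,\omega\,\nabla u_c+O(\rho D\sqrt{e_0}),\qquad\omega=du(V)-(u-u_0).
\]
Here $|\omega|\le2D$. Moreover $\omega$ is a smooth function of $u-u_0$ and $\xi=e^{-2u_0}(v-v^0)$ that is even in $\xi$ and vanishes for $\xi=0$. By Lemma \ref{split}, it suffices to show that the flux of $Z$ out of $\{\rho>\delta,\ r<R\}$ tends to zero as $R\to\infty$ and then $\delta\to0$.

For large $r$, tameness gives $D=O(r^{-1})$ and $\omega=O(\xi^2)=O(\rho^2r^{-4})$. So the flux through $\{r=R\}$ is $O(R^{-1})$, and the flux through the distant part of $\{\rho=\delta\}$ is $O(\delta)$.

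On bounded sets, tameness gives $D\le CL_c$. By Theorem \ref{wein}(3), the term $\rho D\sqrt{e_0}$ contributes $O(\delta|\log\delta|)$. The other term has normal component $\omega\,(1-k_\delta*1_c)$. Its integral over $c$ is $O(\delta|\log\delta|)$ by \eqref{kernel}. For $z\notin c$ it is dominated by $CL_c(z)$, and it tends to zero because $\xi=O(\delta)$.
\end{proof}

If the cut of Proposition \ref{cut} has one rod, Propositions \ref{massbound} and \ref{min} already give $4m\ge4m_\ell+\ell\log(A/A_\ell)$. In general it has several.

\section{The Case with Several Rods}

\subsection{The Sign of the Forces}
Let $(U,v)$ be the solution of Theorem \ref{wein}, and put
\[
a=\ptl_\rho U-i\ptl_zU,\qquad y=\tfrac12e^{-2u}(\ptl_\rho v-i\ptl_zv),
\]
so that $|y|^2=T$. As usual, \eqref{hm} is the integrability condition of
\begin{equation}\label{quad}
\ptl_\rho\alpha-i\ptl_z\alpha=\rho\,(a^2+y^2),
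\end{equation}
and the solution $\alpha$ satisfies \eqref{ham} with $\cS=0$. Since $\nabla\alpha=O(r^{-3})$, we may normalize $\alpha\to0$ at infinity. Then $\alpha$ equals a constant $b_j$ on each $\Gamma_j$, with $b_0=b_N=0$.

The next statement says that the black holes attract across every gap. It excludes equilibrium of several Kerr black holes, which is the theorem of \cite{HKWX2}, and we claim no priority for it. We include a proof because the sign is what we need.

\begin{proposition}\label{force}
For $0<j<N$ we have $b_j<0$.
\end{proposition}

\begin{proof}
By \eqref{ham} and \eqref{hm}, $\Delta\alpha=3|y|^2-|a|^2$. By \eqref{quad}, $|a|^2\le|y|^2+|\nabla\alpha|/\rho$. Hence
\begin{equation}\label{sub}
\Delta\alpha+|\nabla\alpha|/\rho\ge0 .
\end{equation}

Let $r_\pm$ be the distances to the ends of $c_i$, and let
\[
\alpha_i=\frac12\log\frac{(r_++r_-)^2-\ell_i^2}{4r_+r_-}
\]
be the Schwarzschild solution of \eqref{quad}, corresponding to $(U_{c_i},0)$. It is nonpositive, vanishes on $\RR\setminus c_i$ and tends to $-\infty$ on the interior of $c_i$. Since $\rho|\nabla U_{c_i}|\le C$, Theorem \ref{wein}(3) gives $|\nabla(\alpha-\alpha_i)|\le Cd_\ptl^{-1/2}$ near $c_i$. So $\alpha-\alpha_i$ is continuous up to $c_i$, endpoints included. Consequently $\limsup\alpha\le b:=\max_jb_j$ at every point of $\RR\cup\{\infty\}$. Inequality \eqref{sub} can be read as a linear inequality with locally bounded drift. As $\alpha$ is not constant, the strong maximum principle gives $\alpha<b$ in $\HH$.

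Suppose that $b_j=b$ for some $0<j<N$. Along $\Gamma_j$ the function $U$ tends to $-\infty$ at both ends, so $\ptl_zU=0$ at some $z_0\in\Gamma_j$. By Theorem \ref{wein}(2), $a$ and $y$ tend to zero at $z_0$. Thus \eqref{quad} gives
\begin{equation}\label{flat}
\alpha(z_0+i\rho)=b+o(\rho^2).
\end{equation}

For small $\tau,\epsilon>0$ consider
\[
\chi=-\epsilon\rho^2\big(\tau^2+\rho-(z-z_0)^2\big)\quad\text{on}\quad\Omega=\{0<\rho<\tau^2,\ (z-z_0)^2<\tau^2+\rho\}.
\]
In $\Omega$ we have $\ptl_\rho\chi<0$, and using $|\nabla\chi|\le-\ptl_\rho\chi+|\ptl_z\chi|$ we find
\[
\Delta\chi+|\nabla\chi|/\rho\le\epsilon\rho\,(-3+2\rho+2|z-z_0|)<0 .
\]
On the bottom and sides of $\Omega$, $\chi=0\ge\alpha-b$. On the top, $\chi\ge\alpha-b$ once $\epsilon$ is small. At an interior maximum of $\alpha-\chi$ the gradients would agree and $\Delta\alpha\le\Delta\chi$, contrary to \eqref{sub}. Hence $\alpha-b\le\chi$ in $\Omega$, which contradicts \eqref{flat}. So $b_j<b$ for $0<j<N$, and therefore $b=0$.
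\end{proof}

\subsection{Closing the Gaps}

\begin{proposition}\label{merge}
If $N\ge2$, then $\cE(c)>\cE^{\rm Kerr}(|c|)$.
\end{proposition}

\begin{proof}
For $0<s\le1$ let $c(s)$ have the rod lengths and the constants $v_j$ of $c$, with all gaps multiplied by $s$. Put $\varphi(s)=\cE(c(s))$.

Fix $s$ and consider the harmonic map of $c(s)$. Let $Z_j$ be the middle half of the $j$-th gap. Over the slabs $\{z\in Z_j\}$, split the integral of $\rho(|\nabla U|^2+T)$ as $P+Q$, where $P$ contains the $\rho$-derivatives and $Q$ the $z$-derivatives. Integrating the real part of \eqref{quad} from $\rho=0$ to $\infty$, we get
\[
P-Q=-\sum_{0<j<N}b_j|Z_j|>0 .
\]
Now stretch each slab in the $z$-direction by a factor $t>0$, and translate the remaining pieces rigidly. The result is a tame pair for $c(s')$, where $s'=s(1+t)/2$. In \eqref{Edef} only the slab integrals change. By Proposition \ref{min},
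\begin{equation}\label{stretch}
\varphi(s')\le\varphi(s)+(t-1)P+(t^{-1}-1)Q .
\end{equation}
In particular $\varphi(s')<\varphi(s)$ whenever $s'$ is slightly smaller than $s$.

Lemma \ref{split} gives $P+Q\le2\varphi(s)+C$, locally uniformly in $s$. So \eqref{stretch}, applied from $s_k$ to $s=\lim s_k$, shows that $\varphi$ is lower semicontinuous. On any interval $[s_0,s_1]$ it therefore attains its minimum, and it can do so only at $s_0$. Hence $\varphi$ is strictly increasing.

It remains to let $s\to0$. Let $\hat c$ be the convex hull of $c(s)$, and let $(\bar U,v)$ belong to the harmonic map of $c(s)$. The pair $(U_{\hat c}+\bar U,v)$ is tame for the single rod $\hat c$. Its density $e$ is no larger than that of the harmonic map, because $T=\frac14\rho^{-4}e^{4U}|\nabla v|^2$ and $U_{\hat c}\le U_{c(s)}$. By Lemma \ref{split} and Proposition \ref{min},
\[
\varphi(s)\ge\cE^{\rm Kerr}(|\hat c|)+W(c(s))-W(\hat c).
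\]
By \eqref{kerr} and Lemma \ref{split}, the right side tends to $\cE^{\rm Kerr}(|c|)$. Since $\varphi$ is strictly increasing, $\varphi(1)>\cE^{\rm Kerr}(|c|)$.
\end{proof}

\subsection{The Sharp Mass Inequality}

\begin{theorem}\label{main}
Suppose $(g,K)$ are axisymmetric asymptotically de Sitter data with $\Lambda\ge0$ and any number $n$ of black holes, and that \eqref{energy} holds. Then
\[
m\ge\fM(A,J).
\]
If $A>8\pi|J|$ and equality holds, there is an open set containing the end at infinity on which $\mu=0$ and $(g,K-\sqrt{\Lambda/3}\,g)$ is isometric to the whole exterior of a Boyer--Lindquist slice of Kerr with mass $m$ and angular momentum $J$. If $n=0$, equality holds only for the flat slice of de Sitter space (Minkowski space if $\Lambda=0$).
\end{theorem}

\begin{proof}
If $n=0$ then $A=J=0$, and \eqref{id} without rods is Brill's formula
\[
4m=\int_\HH\rho\,(|\nabla U|^2+T+\cS),
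\]
as in \cite{G}. If it vanishes, then $U=T=\cS=0$, and $\alpha=0$ by \eqref{ham}. So $g$ is flat and $K=\sqrt{\Lambda/3}\,g$.

Let $n\ge1$ and $\ell>0$, and take the cut of Proposition \ref{cut}. Propositions \ref{massbound}, \ref{min} and \ref{merge} give
\begin{equation}\label{final}
m\ge m_\ell+\frac\ell4\log\frac A{A_\ell}+\frac14\int_\HH\rho\,\big(\cS_f+|\nabla D|^2\big),
\end{equation}
with strict inequality if $c$ is disconnected. If $A>8\pi|J|$, choose $\ell$ with $A_\ell=A$. If $A\le8\pi|J|$, let $\ell\to0$. In both cases \eqref{penrose} follows.

Suppose that $A_\ell=A$ and $m=m_\ell$. Then $c$ is one rod, $\cS_f=0$, and $D$ is constant. As $D\to0$ at infinity, $(U_f,v_f)$ is the Kerr pair. By \eqref{ham}, the function
\[
\sigma=\alpha_f-\alpha^{\rm Kerr}=\nu_f-\nu^{\rm Kerr}
\]
is harmonic. It vanishes on $\RR\setminus c$ and at infinity. By Lemma \ref{barrier} and the proof of Proposition \ref{massbound}, its negative part on $\{\rho=\delta\}$ tends to zero in $L^1$. Hence $\sigma\ge0$.

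By reflection, $\sigma=\sigma_0\rho/r^2+O_1(r^{-2})$ at infinity, and Hopf's lemma gives $\sigma_0>0$ unless $\sigma\equiv0$. But \eqref{mass} gives $4(m-m_\ell)=\pi\sigma_0$, so $\sigma\equiv0$. Finally, $\cS_f=0$ says that over $f(\HH)$ we have $\mu=0$, $(\tr K)^2=3\Lambda$ and $dB=0$, and that $\mathring K$ has only the components determined by $v$. After a change of $\phi$, these are the stated data.
\end{proof}

The inequality also holds in its customary form, in which only the exterior of the horizon is given.

\begin{corollary}\label{bdry}
Let $\Sigma$ be $\RR^3$ minus finitely many disjoint open balls centred on the axis. Let $(g,K)$ be smooth axisymmetric data on $\Sigma$ that satisfy \eqref{constraints} and \eqref{energy}, and that behave near infinity as in Definition \ref{data}. Suppose $\ptl\Sigma$ is minimal and no surface enclosing it has smaller area. Then $m\ge\fM(|\ptl\Sigma|,J)$.
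\end{corollary}

\begin{proof}
Let $h$ be the metric of the orbit space, $e^u=|\ptl_\phi|$ and $\gamma=e^{2u}h$. Areas of invariant surfaces are $2\pi$ times $\gamma$-lengths. Equation \eqref{ham} with $\cS\ge0$ says that the Gauss curvature of $\gamma$ satisfies $K_\gamma\ge|d\Phi|^2_\gamma$.

Each component of $\ptl\Sigma$ is a stable minimal sphere, and projects to a $\gamma$-geodesic with arclength $s$. Let $\psi>0$ be the first eigenfunction of its stability operator, which is invariant, and put $w=e^u\psi$. The mean curvature of an invariant surface is $e^u$ times the $\gamma$-geodesic curvature of its arc. Linearizing this relation, stability gives $w''+K_\gamma w\le0$. Along the geodesic attach the half strip
\[
\gamma=w(s)^2dt^2+ds^2,\qquad\Phi=\Phi(s),\qquad t\ge0 .
\]
Its curvature is $-w''/w\ge|\Phi'(s)|^2$. The seam is a geodesic from both sides and so carries no curvature. Thus $K_\gamma\ge|d\Phi|_\gamma^2$ holds on the extended surface, with $K_\gamma$ locally bounded off the axis.

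Doubled across the axis, the extended $h$ is a Lipschitz metric on a plane with finitely many cylindrical ends. It has a global $C^1$ isothermal coordinate that commutes with the reflection and differs from the given one by $O(r^{-1})$ at infinity. The ends become punctures satisfying condition (2). The mass is unchanged, and all the requirements of Remark \ref{low} are met.

Finally, take any family of arcs that separates these punctures from infinity, and add the half strips to the region it encloses. Each point of the seam that is exposed in this way lies on a line $s=\mathrm{const}$ which the arcs cross inside the strip. Since $\gamma\ge ds^2$ there, the length of the boundary does not increase. The new boundary encloses $\ptl\Sigma$, so $A=|\ptl\Sigma|$. The proof of Theorem \ref{main} now applies.
\end{proof}

We close with some comments on the scope of these results.
\begin{itemize}
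\item Formula \eqref{final} keeps the explicit character of the mass formulas of \cite{G}. When $A_\ell=A$, the excess $m-\fM(A,J)$ controls the matter, the deficit $3\Lambda-(\tr K)^2$ and the distance to a harmonic map outside the cut.
\item For maximal vacuum data with $\Lambda=0$, each component of the horizon in Corollary \ref{bdry} satisfies $A_i\ge8\pi|J_i|$ \cite{DR}. The corollary then gives $m^2\ge A/16\pi+4\pi J^2/A$, with $A=\sum A_i$ and $J=\sum J_i$, under no further condition.
\item For $\Lambda>0$ the horizons here are minimal surfaces, not marginally trapped surfaces of $(g,K)$. For $J\neq0$ we do not assert that the equality data lie in Kerr-de Sitter.
\end{itemize}
We have not treated rigidity on the branch $A\le8\pi|J|$ with $n\geq1$, electric charge, or the non-maximal case with $\Lambda=0$. For a connected horizon, the last two are covered by \cite{OAI}.

\begin{thebibliography}{99}
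\bibitem{ABM} V. Agostiniani, S. Borghini and L. Mazzieri, \emph{Mass-type invariants in the presence of a cosmological constant}, arXiv:2603.01543.
\bibitem{ALP} R. Avalos, E. Ling and A. Piubello, \emph{On energy and its positivity in spacetimes with an expanding flat de Sitter background}, Class. Quantum Grav. 43 (2026), 095006.
\bibitem{Beu} A. Beurling, \emph{An extension of the Riemann mapping theorem}, Acta Math. 90 (1953), 117--130.
\bibitem{Bray} H. Bray, \emph{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. 59 (2001), 177--267.
\bibitem{Brill} D. Brill, \emph{On the positive definite mass of the Bondi-Weber-Wheeler time-symmetric gravitational waves}, Ann. Phys. 7 (1959), 466--483.
\bibitem{C} P. T. Chru\'sciel, \emph{Mass and angular-momentum inequalities for axi-symmetric initial data sets I. Positivity of mass}, Ann. Phys. 323 (2008), 2566--2590.
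\bibitem{CN} P. T. Chru\'sciel and L. Nguyen, \emph{A lower bound for the mass of axisymmetric connected black hole data sets}, Class. Quantum Grav. 28 (2011), 125001.
\bibitem{Dain} S. Dain, \emph{Proof of the angular momentum-mass inequality for axisymmetric black holes}, J. Differential Geom. 79 (2008), 33--67.
\bibitem{DR} S. Dain and M. Reiris, \emph{Area--angular-momentum inequality for axisymmetric black holes}, Phys. Rev. Lett. 107 (2011), 051101.
\bibitem{G} N. Gudapati, \emph{On 3+1 Lorentzian Einstein manifolds with one rotational isometry}, arXiv preprint, March 2017.
\bibitem{HKWX1} Q. Han, M. Khuri, G. Weinstein and J. Xiong, \emph{The mass-angular momentum inequality for multiple black holes}, arXiv preprint, 2025.
\bibitem{HKWX2} Q. Han, M. Khuri, G. Weinstein and J. Xiong, \emph{Kerr black hole uniqueness}, arXiv:2608.23325.
\bibitem{HI} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. 59 (2001), 353--437.
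\bibitem{KSW} M. Khuri, B. Sokolowsky and G. Weinstein, \emph{A Penrose-type inequality with angular momentum and charge for axisymmetric initial data}, arXiv:1902.00501.
\bibitem{LT} Y. Y. Li and G. Tian, \emph{Regularity of harmonic maps with prescribed singularities}, Comm. Math. Phys. 149 (1992), 1--30.
\bibitem{LZ} Z. Liang and X. Zhang, \emph{Spacelike hypersurfaces with negative total energy in de Sitter spacetime}, J. Math. Phys. 53 (2012), 022502.
\bibitem{LXZ} M. Luo, N. Xie and X. Zhang, \emph{Positive mass theorems for asymptotically de Sitter spacetimes}, Nuclear Phys. B 825 (2010), 98--118.
\bibitem{OAI} OpenAI, \emph{The Kerr--Newman Penrose inequality for axisymmetric electrovacuum exteriors}, preprint, October 2026, github.com/openai/math.
\bibitem{SZ} R. Schoen and X. Zhou, \emph{Convexity of reduced energy and mass angular momentum inequalities}, Ann. Henri Poincar\'e 14 (2013), 1747--1773.
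\bibitem{W1} G. Weinstein, \emph{On rotating black holes in equilibrium in general relativity}, Comm. Pure Appl. Math. 43 (1990), 903--948.
\bibitem{W2} G. Weinstein, \emph{The stationary axisymmetric two-body problem in general relativity}, Comm. Pure Appl. Math. 45 (1992), 1183--1203.
\end{thebibliography}

\end{document}
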